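# One supersingular prime implies infinitely many

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an elliptic curve over an arbitrary number field has infinitely many supersingular primes as soon as it has one unramified prime of degree one with Frobenius trace zero. The same argument extends Elkies's theorem to every quaternionic Shimura curve, with no hypothesis on genus, class numbers or reduction. It also produces supersingular primes satisfying congruence conditions.

## 1. Introduction

Charles [Cha] proved that two elliptic curves over a number field have geometrically isogenous reductions at infinitely many primes. He deduced that an elliptic curve either has infinitely many supersingular primes, or acquires complex multiplication by each imaginary quadratic field infinitely often. He noted that very little is known about the first alternative in general. Height arguments produce primes at which a point meets a CM point, but they do not distinguish supersingular from ordinary meetings.

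### Previous results

- Elkies [E1, E2] proved that $E$ has infinitely many supersingular primes if its field of definition has a real place. He also proved this if some prime $\equiv1\pmod 4$ occurs to an odd power in the norm of $j(E)-1728$.
- Jao [J] treated most $\mathbb Q$-curves of degree $3,5,7,11,13$ or $19$.
- Jao and Sadykov (in their theses), Baba–Granath [BG] and Chen [C1] treated certain abelian surfaces with quaternionic multiplication of discriminant $6$, $21$ or $33$.
- Li, Mantovan, Pries and Tang [LMPT] treated certain Jacobians of curves $y^5=x(x-1)(x-t)$.
- Chen [C2] treated certain Kuga–Satake varieties, including certain Mumford fourfolds attached to eight cubic fields.

In all these cases the moduli curve is $\mathbb P^1$. Finding infinitely many supersingular primes that satisfy a prescribed congruence is recorded as an open problem in [LMPT, §1.3]. A related dichotomy is proved in [W].

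### New results

**Theorem A.** *Let $E$ be an elliptic curve over any number field $k_1$. Suppose $E$ has one prime $\mathfrak p$ of good reduction with $(k_1)_{\mathfrak p}=\mathbb Q_p$ and $a_{\mathfrak p}(E)=0$.*

1. *Then $E$ has infinitely many supersingular primes.*
2. *If the conjugates $E^\sigma$, for $\sigma:k_1\to\overline{\mathbb Q}$, are pairwise non-isogenous over $\overline{\mathbb Q}$, then $a_{\mathfrak q}(E)=0$ for infinitely many primes $\mathfrak q$ of degree one.*

The hypothesis is certified by a single point count. For example, take $j=1728+4i$, to which neither criterion of Elkies applies. At one prime of $\mathbb Q(i)$ above $13$, it reduces to the supersingular invariant $5$. At the other it reduces to the ordinary invariant $6$, so the curve is not isogenous to its conjugate. Both parts apply to any model with good reduction at the first prime.

**Theorem B.** *Let $x$ be an algebraic point of a Shimura curve attached to a quaternion algebra over a totally real field $F$. Suppose some complex conjugation in $\operatorname{Gal}(\overline F/F)$ carries $x$ into its own Hecke orbit. This holds, for instance, if $F(x)$ has a real place. Then $x$ has supersingular reduction at infinitely many primes.*

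**Theorem C.** *Let $E$ be an elliptic curve over a number field with a real place, and let $m\ge1$. There are infinitely many primes $p$ such that $-p$ is a square modulo $m$ and $E$ is supersingular at a prime above $p$.*

In particular, every $E/\mathbb Q$ has infinitely many supersingular primes $p\equiv23\pmod{24}$, and infinitely many that are inert in any given imaginary quadratic field.

**Corollary D.**

1. *Let $A$ be an abelian variety over $\overline{\mathbb Q}\subset\mathbb C$ that is isogenous to its complex conjugate and whose Mumford–Tate domain has dimension one. Then $A$ has basic reduction at infinitely many primes: a power of Frobenius is central in the Mumford–Tate group. If $A$ has no factor of type IV, these reductions are supersingular.*
2. *Every $\mathbb Q$-curve has infinitely many supersingular primes. So does every abelian surface with quaternionic multiplication, and every fourfold of Mumford's type, whose field of moduli has a real place.*
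3. *Every K3 surface of geometric Picard number $19$ over a number field with a real place has infinitely many supersingular reductions.*
4. *Let $\sum a_nq^n$ be a newform of weight $2$ and character $\epsilon$, with $a_p^2/\epsilon(p)\in\mathbb Q$ for all good $p$. Then $a_p=0$ for infinitely many $p$.*

We do not settle the problem for all elliptic curves. For instance, a curve over $\mathbb Q(i)$ with a rational point of order $4$ has no prime as in Theorem A.

### Method

Like Elkies, we apply quadratic reciprocity to values of a function $f$ that vanishes at points with CM by a field $F(\sqrt{-D})$. Like Charles, we move through a Hecke orbit.

Genus theory lets us take $f$ to be a norm from an auxiliary quadratic field. This kills the Hilbert symbol $(f,-D)$ at every place we wish to avoid, with no analysis of bad reduction. We then keep $f$ fixed and move $x$ by Hecke operators until the symbol at one distinguished place is $-1$.

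That place may be real or supersingular. The two cases run in parallel because canonical liftings form a $p$-adic analogue of $\mathbb C\setminus\mathbb R$, as emphasized by Gross [G2].

## 2. Standard facts

Let $B$ be a quaternion algebra over a totally real field $F$, split at exactly one real place. Let $G=B^\times/F^\times$, viewed as an algebraic group over $F$. For an open compact subgroup $U\subset G(\mathbb A_{F,f})$, let $\mathrm{Sh}_U$ be the canonical model over $F$. Every Shimura curve attached to $B$ maps finitely onto one of these. The $j$-line is the case $B=M_2(\mathbb Q)$, $U=\mathrm{PGL}_2(\widehat{\mathbb Z})$.

We treat two cases together.

- **Case R.** Here $v$ is a real place of $F$, $L=\mathbb C$, $\mathbb A=\mathbb A_{F,f}$, and $\mathcal S=\varprojlim\mathrm{Sh}_U$.
- **Case P.** Here $F=\mathbb Q$, $B=M_2(\mathbb Q)$, $v=p$, $L=\mathbb Q_{p^2}$, and $\mathbb A$ is the ring of finite adeles away from $p$. The level at $p$ is always $\mathrm{PGL}_2(\mathbb Z_p)$, and $\mathcal S$ is the limit over levels away from $p$.

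The group $G(\mathbb A)$ acts on $\mathcal S$ on the right, commuting with the Galois action. We use the following known facts.

**(S1) CM points** [YZZ, §3.1]. A non-CM point of $\mathcal S$ has trivial stabilizer in $G(\mathbb A)$. A point with CM by $K$ determines an adelic embedding of $K$ in $B$, and its stabilizer is an infinite subgroup of $K^\times/F^\times$. Let $z$ be its image in $\mathrm{Sh}_U$, and let $U_z\subset\mathbb A_{K,f}^\times$ be the preimage of $U$. Then $K\cdot F(z)$ is the class field of $K$ with group $\mathbb A_{K,f}^\times/K^\times U_z$.

**(S2) Reduction** [Ca; CV, §3.1; KM]. For almost all finite places $q$, the compactification of $\mathrm{Sh}_U$ has a smooth projective model at $q$, with finitely many supersingular points. For modular curves this holds whenever the level at $q$ is hyperspecial. Hecke correspondences away from $q$ preserve supersingularity. If $q$ is inert in $K$, every point with CM by $K$ has supersingular reduction.

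**(S3) Uniformization at $v$** [YZZ, §3.1; Sh; RZ, Ch. 6]. There is a quaternion algebra $B'$ over $F$, with group $G'=B'^\times/F^\times$ and $G'(\mathbb A)=G(\mathbb A)$. There is also a space $\mathcal M$ with commuting continuous actions of $G'(F_v)$ and $\operatorname{Gal}(\overline F_v/F_v)$. They are as follows.

- In Case R, $B'$ is split at $v$ and ramified at the other real places, and $\mathcal M=\mathbb C\setminus\mathbb R$.
- In Case P, $B'$ is ramified at $p$ and $\infty$. The space $\mathcal M$ is the generic fibre of the Lubin–Tate space modulo $p^{\mathbb Z}$, a union of two open discs, with its Weil descent datum.

The set
$$G'(F)\backslash\big(\mathcal M\times G(\mathbb A)\big)$$
is $\mathcal S(\overline F_v)$ in Case R, and its supersingular part in Case P. This identification is Hecke-equivariant, and Galois acts through $\mathcal M$ alone. We write $[m,g]$ for its points and for their images at finite level. At finite level, $m\mapsto[m,g]$ has discrete fibres and is a local isomorphism except above finitely many *elliptic* points.

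**(S4) Special points.** In Case R, call every point of $\mathcal M$ special. In Case P, call a point special if its formal group has endomorphism ring $\mathbb Z_{p^2}$.

Special points correspond bijectively to $F_v$-embeddings $L\to B'_v$. The group $G'(F_v)$ acts by conjugation, and Galois acts through $\operatorname{Gal}(L/F_v)$. In Case P this is the theory of canonical liftings [G1], with the embedding normalized by its action on the Lie algebra.

After extension of scalars, there is an étale $G'(F_v)$-equivariant map $\mathcal M\to\mathbb P^1$, where the action on $\mathbb P^1$ is by fractional linear transformations. It is the inclusion in Case R and the period map [GH] in Case P.

## 3. Set-up

### The field of the Hecke orbit

Fix a non-CM point $\tilde x\in\mathcal S(\overline F)$. As in Elkies's theory of $k$-curves [E3], define a number field $k\supset F$ by
$$\operatorname{Gal}(\overline F/k)=\{\sigma:\ \sigma\tilde x\in\tilde x\,G(\mathbb A)\}.$$
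By (S1), the equation $\sigma\tilde x=\tilde x\rho(\sigma)$ defines a continuous homomorphism $\rho:\operatorname{Gal}(\overline F/k)\to G(\mathbb A)$. Its image is compact, so it lies in an open compact subgroup $U=\prod U_q$.

Let $X$ be the compactified Shimura curve of level $U$. It is smooth, projective and connected over $F$. The image $x$ of $\tilde x$ lies in $X(k)$.

For each place $w\mid v$ of $k$, choose an $F$-embedding $\iota_w:\overline F\to\overline F_v$ inducing $w$. The definition of $k$ gives:

$$\text{for distinct }w,\text{ the points }\iota_w\tilde x\text{ lie in distinct }G(\mathbb A)\text{-orbits.}\tag{1}$$

### Seeds

Call $w\mid v$ a *seed* if $k_w=F_v$ and $\iota_w\tilde x=[m_w,g_w]$ with $m_w$ special. In Case R, the seeds are the real places above $v$. Our main technical result is the following.

**Theorem 1.** *Suppose there is a seed. In Case P, suppose also that $k$ has no real place. Then $x$ is supersingular at infinitely many places of $k$ of odd residue degree over $F$.*

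Let $w$ be a seed. Elements of the local Galois group that are trivial on $L$ fix $\iota_w\tilde x$. If $\sigma$ is nontrivial on $L$, then
$$[\overline m_w,g_w]=[m_w,g_w\rho(\sigma)].$$
So some $c_w\in G'(F)$ sends $m_w$ to $\overline m_w$. Its square fixes $m_w$, and is therefore trivial by (S1). Thus $c_w$ is an involution, and
$$\rho(\sigma)=g_w^{-1}c_wg_w\in U.\tag{2}$$

Lift $c_w$ to an element of $B'$ of trace zero, and put
$$M_w=F[c_w],\qquad T_w=M_w^\times/F^\times,\qquad V_w=\{u\in B':uc_w=-c_wu\}.$$
Then $M_w$ is a quadratic étale algebra and $V_w$ is a free $M_w$-module of rank one. The embedding $m_w$ sends the trace-zero elements of $L$ into $V_w\otimes F_v$. By Skolem–Noether, we may choose the representatives $(m_w,g_w)$ so that seeds with isomorphic $M_w$ have the same $c_w$.

Fix a seed $w_0$, with $M_{w_0}$ split if there is such a seed. A split $M_w$ can occur only in Case R with $B=M_2(\mathbb Q)$. Write $c,M,T,V,g_0$ for the data of $w_0$. Call a seed *principal* if $M_w\cong M$. For every other seed, $M_w$ is a field.

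### The CM field

**Lemma 2.** *There is a totally positive $D\in F$ such that $F_v(\sqrt{-D})=L$, and such that the equation $u^2=-D$ has a solution in $V$ but no solution in $V_w$ for any non-principal seed $w$.*

*Proof.* For each non-principal seed $w$, choose a large prime $r_w$ that is split in $M$ and inert in $M_w$. Take these primes to be distinct. The quadratic form $u\mapsto u^2$ is hyperbolic on $V\otimes F_{r_w}$. On $V_w\otimes F_{r_w}$ it is unimodular and anisotropic, so its nonzero values have even valuation.

By weak approximation, choose $u\in V$ such that $u^2$ has odd valuation at each $r_w$ and $F_v[u]\cong L$. Put $D=-u^2$. It is positive at the real places other than $v$ because $B'$ is ramified there. ∎

Put $K=F(\sqrt{-D})$ and fix $\sqrt{-D}\in L$. Special points of $\mathcal M$ are now the elements $u\in B'_v$ with $u^2=-D$, and Galois conjugation is $u\mapsto-u$. Write $\gamma\cdot u=\gamma u\gamma^{-1}$. Let $u_w$ correspond to $m_w$, and put $u_0=u_{w_0}$. For a special point $u$,

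$$[u,g]\text{ has CM by }K\iff u\in B'.\tag{3}$$

Indeed, the stabilizer of $[u,g]$ is conjugate to the centralizer of $u$ in $G'(F)$. This centralizer is nontrivial exactly when $u$ is proportional to some $u'\in B'$, and the CM field is then $F[u']$. If that field is $K$, rescale so that $u'^2=-D$. Then $u=\pm u'$.

Let $Q$ be the affine conic $\{u\in V:u^2=-D\}$. It has a rational point, so it satisfies weak approximation. By Hilbert 90, $T$ acts simply transitively on it. For $u\in Q(F)$, let $z(u)$ be the closed point of $X$ underlying $[u,g_0]$.

For a seed $w$ and $t\in T_w(F_v)$, the point $[t\cdot u_w,g_w]$ of $X$ is $F_v$-rational. Its conjugate is $[c_wt\cdot u_w,g_w]=[t\cdot u_w,c_wg_w]$, which is the same point by (2). In particular, $F(z(u))$ embeds in $F_v$.

### Hecke cycles

Fix two odd primes $\ell,\ell'\ne v$ of $F$ at which $U$ is hyperspecial and which split in $K$ and in every $M_w$. Let $S_n\subset G(F_\ell)/U_\ell$ be the sphere of radius $n\geq1$ in the Bruhat–Tits tree. Define $S'_{n'}$ at $\ell'$ in the same way.

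A *Hecke cycle* is a set
$$y=\{\tilde xhU:h\in S\}\subset X(\overline F),\qquad S=S_n\ \text{ or }\ S=S_n\times S'_{n'}.$$
It is stable under $\operatorname{Gal}(\overline F/k)$, has even cardinality, and lies on one geometric component of $X$. Since $G(\mathbb A)$ acts freely on the orbit of $\tilde x$, the cycle avoids any given finite set once the radii are large.

For $f\in F(X)^\times$ and large radii, put
$$f(y)=\prod_{P\in y}f(P)\in k^\times,\qquad b(f,y)=N_{k/F}\,f(y)\in F^\times.$$
The Hilbert symbols satisfy
$$(b(f,y),-D)_q=\prod_{w\mid q}(f(y),-D)_w.$$
Let $Z(f)$ be the set of closed points at which $f$ has odd order.

**Lemma 3.** *Suppose $Z(f)$ consists of points with CM by $K$. Let $q$ be a finite place that is unramified in $K$ and at which (S2) holds, and let $w\mid q$. If $(f(y),-D)_w=-1$, then $w$ has odd residue degree over $q$ and $x$ is supersingular at $w$.*

*Proof.* The hypothesis forces $q$ to be inert in $K$, so $q\neq\ell,\ell'$. It also forces the residue degree and $\operatorname{ord}_wf(y)$ to be odd.

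Suppose $x$ is not supersingular at $w$. By (S2), the reduction of $y$ at $w$ misses the closure of $Z(f)$. This reduction lies on a single component of the smooth special fibre. The semilocal ring of the model at these points is regular, hence factorial. So
$$f=\pi^a\,g^2\,\eta,$$
where $\pi\in F$ is a uniformizer at $q$, $g\in F(X)^\times$, and $\eta$ is a unit of that ring. Since $|y|$ is even, $\operatorname{ord}_wf(y)$ is even. This is a contradiction. ∎

## 4. Changing the symbol at $v$

**Proposition 4.** *There is an open neighbourhood $\Omega$ of $u_0$ in $Q(F_v)$ with the following property. Suppose $Z(f)$ is nonempty and consists of non-elliptic points $z(u)$ with $u\in\Omega\cap Q(F)$. Then there are Hecke cycles $y$ of arbitrarily large radii with $(b(f,y),-D)_v=-1$.*

*Proof.* Write $\chi=(\,\cdot\,,-D)_v$. This is the sign in Case R and $(-1)^{\operatorname{ord}_p}$ in Case P. Let $y_n$ be the Hecke cycle attached to $S_n$.

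**Step 1. The contribution of a seed.** Let $w$ be a seed. By (2), the local Galois group acts on $S_n$ through $\operatorname{Gal}(L/F_v)$, by means of $g_w^{-1}c_wg_w$. An orbit of size two contributes to $f(y_n)$ a norm from $L$, on which $\chi$ is trivial.

Since $\ell$ is odd and split in $M_w$, the fixed vertices of the involution form an apartment through the base vertex. So exactly two points of $y_n$ are fixed. They are $[u_w,\tau_w^{\pm n}g_w]$, where $\tau_w$ is a uniformizer in $T_w(F_\ell)\cong F_\ell^\times$.

Let $U^*=\bigcap_w g_wUg_w^{-1}$, the intersection over all seeds. Class numbers of tori are finite, so there are $N\ge1$ and $\theta_w\in T_w(F)$ with $\theta_w\tau_w^N\in U^*$ for every seed $w$. Each $\theta_w$ has nonzero valuation at $\ell$, and hence has infinite order.

Define an open subgroup $H_w\subset T_w(F_v)$ containing $\theta_w$ as follows.

- In Case R, $H_w\cong\mathbb R_{>0}$ is the identity component of $T_w(F_v)\cong\mathbb R^\times$. We double $N$ if necessary.
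- In Case P, $H_w$ is the closure of $\theta_w^{\mathbb Z}$. It is open because $T_w(\mathbb Q_p)$ is a compact $p$-adic Lie group of dimension one.

Make the same choices $\theta,H$ for all principal seeds, and put $\Omega=H\cdot u_0$. None of these choices depends on $f$.

For $t\in H_w$ set
$$\varphi_w(t)=\chi\big(f([t\cdot u_w,g_w])\big).$$
This function extends across zeros and poles of even order. By (3), it is locally constant near every $t$ with $t\cdot u_w\notin B'$. We have shown that
$$(f(y_{Nn}),-D)_w=\varphi_w(\theta_w^n)\,\varphi_w(\theta_w^{-n}).\tag{4}$$

If $w$ is not principal, Lemma 2 shows that $\varphi_w$ is locally constant on all of $H_w$. Then (4) equals $1$ in Case R, since $H_w$ is connected. It is periodic in $n$ in Case P, since $H_w$ is profinite.

**Step 2. The other places above $v$.** In Case R these places are complex and contribute $1$. In Case P we show that their contributions are eventually periodic in $n$. Let $w\mid p$ be a place that is not a seed.

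If $x$ is not supersingular at $w$, the symbol is $1$ by Lemma 3. Otherwise write $\iota_w\tilde x=[m,g]$. If $m$ is special, then $\iota_w\tilde x$ is fixed by $\operatorname{Gal}(\overline{\mathbb Q}_p/L)$, so $k_w\subset L$. As $w$ is not a seed, $k_w=L$, and the symbol is again $1$.

Suppose that $m$ is not special. The semilocal ring of the model of $X$ at its supersingular points modulo $p$ is factorial. After multiplying $f$ by a square, we may therefore assume that every zero or pole of $f$ with supersingular reduction lies in $Z(f)$.

Every geometric point of $Z(f)$ is special. Indeed, a curve with CM by $K$ is special exactly when its endomorphism ring is maximal at $p$, and this condition is Galois-invariant. So $f$ has no zero or pole at the points $[a_p\cdot m,a^p]$ with $a\in G'(\mathbb A_{\mathbb Q,f})$. Hence
$$\psi(a)=\operatorname{ord}_pf([a_p\cdot m,a^p])$$
is a locally constant function on the compact space $G'(\mathbb Q)\backslash G'(\mathbb A_{\mathbb Q,f})/U$. It is right-invariant under an open subgroup of $G'(\mathbb Q_p)$, so it factors through a finite double coset set. Its values lie in $\frac1e\mathbb Z$ for some $e\geq 1$.

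Let $A_n$ be the operator of summation over $S_n$, acting on functions on this finite set. It is an integer matrix, and
$$A_{n+1}=A_1A_n-\ell A_{n-1}\qquad(n\ge2).$$
So $A_n$ is eventually periodic modulo $2e$. The symbol $(f(y_n),-D)_w$ is $-1$ raised to the integer $[k_w:\mathbb Q_p]\,(A_n\psi)(1,g)$. It is therefore eventually periodic.

Combining Steps 1 and 2, for large $n$ we have
$$(b(f,y_{Nn}),-D)_v=\kappa(n)\,\Phi(\theta^n),\qquad \Phi(t)=\prod_{w\text{ principal}}\varphi_w(t)\,\varphi_w(t^{-1}).\tag{5}$$
Here $\kappa=1$ in Case R, and $\kappa$ is periodic in Case P.

**Step 3. The function $\Phi$ has a singularity.** Choose $t_0\in H$ such that $u_1=t_0\cdot u_0$ is rational and $z(u_1)\in Z(f)$. We claim that every neighbourhood of $t_0$ contains nonempty open sets on which $\Phi=1$ and on which $\Phi=-1$.

First consider the factor $\varphi_{w_0}(t)$. The image of $u_0$ in $\mathbb P^1$ under the map of (S4) is an eigenline of $u_0$. It is not an eigenline of $c$, because $c$ and $u_0$ anticommute. So the torus $T$ moves it with nonzero velocity.

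Since $z(u_1)$ is not elliptic, the map $t\mapsto[t\cdot u_0,g_0]$ is an analytic immersion at $t_0$. In a local coordinate $s$ centred at $t_0$, the function $f$ therefore has the form $as^{\nu}(1+o(1))$, with $a\neq0$ and $\nu$ odd. Thus $\varphi_{w_0}=\chi(a)\chi(s)$ near $t_0$, and this factor has the claimed property.

It remains to see that every other factor of $\Phi$ is locally constant at $t_0$. Suppose $t_0^{\pm1}\cdot u_w$ is rational for a principal seed $w$. It then equals $\gamma\cdot u_1$ for some $\gamma\in T(F)$.

- With the sign $+$, we get $u_w=\gamma\cdot u_0$. By (1), $w=w_0$, which is the factor already treated.
- With the sign $-$, let $\delta\in G'(F)$ be the class of $u_1$. It fixes $u_1$ and acts on $T$ by inversion. Hence
$$u_w=\gamma t_0\cdot u_1=\gamma\delta t_0^{-1}\cdot u_1=\gamma\delta\cdot u_0.$$
Again $w=w_0$ by (1). But then the nontrivial element $\gamma\delta\in G'(F)$ fixes $u_0$. This is impossible because $\tilde x$ is not CM.

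The claim follows.

**Step 4. Density.** There are three situations.

*Case P.* Let $n_0$ be a period of $\kappa$. The closures of the sets $\{\theta^n:n\equiv a\bmod n_0,\ n\gg0\}$ are open cosets that cover $H$. Choose $a$ so that the corresponding coset contains $t_0$. By Step 3, the symbol (5) takes both values for arbitrarily large $n\equiv a\pmod{n_0}$.

*Case R, with $M$ a field.* Among the real places of $F$, only $v$ splits in $M$. By Dirichlet's unit theorem, there is $\varepsilon\in T(F)\cap U^*$ of infinite order. Squaring it, we may assume $\varepsilon\in H$. Then $\Phi(\varepsilon t)=\Phi(t)$.

Valuations at $\ell$ show that $\theta$ and $\varepsilon$ are multiplicatively independent. So the large powers of $\theta$ are dense in the circle $H/\varepsilon^{\mathbb Z}$. By Step 3, the symbol (5) takes both values for arbitrarily large $n$.

*Case R, with $M$ split.* Use the cycles attached to $S_{Nn}\times S'_{Nn'}$. Enlarge $N$ if necessary, and define $\theta'$ at $\ell'$ as in Step 1. We may assume $\theta,\theta'>1$ in $H\cong\mathbb R_{>0}$.

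The argument of Step 1 now gives four fixed points for each seed. Non-principal seeds again contribute $1$, so the symbol is
$$\Phi(\theta^n\theta'^{\,n'})\,\Phi(\theta^n\theta'^{-n'}).$$
For a principal seed, the geodesic $H\cdot u_w$ joins two cusps. Hence $\Phi(t)$ is constant for large $t$, and the first factor is eventually constant.

The elements $\theta$ and $\theta'$ are multiplicatively independent. So the numbers $\theta^n\theta'^{-n'}$ with $n,n'\gg0$ are dense in $H$. Step 3 completes the proof. ∎

## 5. Genus theory

**Lemma 5.** *Let $e\in F^\times$ be a square in $F_v$. Suppose that at each finite place $q$ one of the following holds:*

- *(a) $e$ or $-De$ is a square in $F_q$;*
- *(b) $U_q$ is hyperspecial and $F(\sqrt e)/F$ is unramified at $q$;*
- *(c) $M\otimes F_q$ is split.*

*Let $P$ be the finite set of finite places where (a) and (b) both fail. Suppose $u\in Q(F)$ lies outside a sufficiently large compact subset of $Q(F_q)$ for each $q\in P$. Then $\sqrt e\in F(z(u))$.*

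*Proof.* Put $z=z(u)$ and identify $K$ with $F[u]$. The extension $K(\sqrt e)/K$ corresponds to the idele class character
$$a\mapsto\prod_q(Na_q,e)_q.$$
We show that each local factor is trivial on $U_z$. For $q\neq v$, the $q$-component of $U_z$ consists of those $a\in F_q[u]^\times$ whose class lies in the $q$-component of $g_0Ug_0^{-1}$.

In case (a), the symbol $(Na,e)_q$ is trivial for every $a\in K_q^\times$. This covers $q=v$ in Case P.

In case (b), $Na$ has even valuation, so the symbol is trivial.

Now let $q\in P$, so that $B'_q\cong M_2(F_q)$ by (c). Write $a=\alpha+\beta u$. The ratio $\|a\|^2/|\det a|$ is bounded on any compact subset of $\mathrm{PGL}_2(F_q)$. Hence
$$|\beta|^2\|u\|^2\le C\,|\alpha^2+D\beta^2|,$$
with $C$ independent of $u$. When $\|u\|$ is large, this forces $\beta/\alpha$ to be small. Then $Na=\alpha^2(1+D\beta^2/\alpha^2)$ is a square.

By (S1), $\sqrt e\in K\cdot F(z)$. So $e$ or $-De$ is a square in $F(z)$. But $F(z)$ embeds in $F_v$, where $-De$ is not a square. ∎

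For $q\in P$ the space $Q(F_q)\cong F_q^\times$ is not compact. By weak approximation, the points $u$ allowed by the lemma are dense in $Q(F_v)$. The same holds if we impose its conditions for finitely many elements $e$ at once.

**Lemma 6.** *Let $R/F$ be generated by the square roots of finitely many elements $e$ as in Lemma 5. Then there are a function $f$, with $Z(f)$ consisting of points with CM by $K$, and a Hecke cycle $y$, such that*
$$b(f,y)\in N_{R/F}R^\times\qquad\text{and}\qquad(b(f,y),-D)_v=-1.$$

*Proof.* By Lemma 5 and the remark after it, there are infinitely many non-elliptic closed points $z=z(u)$ with $u\in\Omega\cap Q(F)$ and $R\subset F(z)$. Above each of them choose a closed point $z'$ of $X_R$. It has the same residue field as $z$.

By the Mordell–Weil theorem, $\operatorname{Pic}(X_R)/2$ is finite. So for two distinct such points $z_1,z_2$, there is a rational function $f'$ on $X_R$ with
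$$\operatorname{div}f'=z_1'-z_2'+2W$$
for some divisor $W$. Put $f=N_{R/F}f'$. Then $Z(f)=\{z_1,z_2\}$.

For large radii, $b(f,y)$ is the value of $f$ on an $F$-rational zero-cycle that avoids the image of $\operatorname{div}f'$. It is therefore the norm from $R$ of the value of $f'$ on that cycle. Choose $y$ by Proposition 4. ∎

## 6. Proofs of the theorems

### Proof of Theorem 1

Let $\Sigma$ be a finite set of places of $F$ with $v\notin\Sigma$. In Case R it is to contain all real places other than $v$. In Case P it is to contain only finite places.

Take $\Sigma$ so large that every finite place $q\notin\Sigma\cup\{v\}$ has the following properties: $q$ is odd, $D$ and $c^2$ are units at $q$, $U_q$ is hyperspecial, and (S2) holds at $q$. Since $\Sigma$ can be enlarged at will, it suffices to find one place of the required kind lying above some $q\notin\Sigma\cup\{v\}$.

By Dirichlet's theorem for ray classes, there is $d\in F^\times$ such that:

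- $d$ is a square at $v$, and $d>0$ in Case P;
- $-Dd$ is a square at every place of $\Sigma$;
- outside $\Sigma\cup\{v\}$, $d$ is a unit except at one prime $r$, where it has valuation one.

We claim that $r$ splits in $M$. The product formula for the symbol $(d,c^2)$ gives
$$(d,c^2)_r=\prod_{q\in\Sigma}(-D,c^2)_q.$$
By Lemma 2, the quaternion algebra $(-D,c^2)$ is $B'$. In Case R, $\Sigma$ contains all its ramified places, which are even in number. In Case P, $\Sigma$ contains none of them. So the product is $1$, and $c^2$ is a square at $r$.

Hence $e=d$ satisfies the hypotheses of Lemma 5. Condition (a) holds at the finite places of $\Sigma\cup\{v\}$, condition (c) holds at $r$, and condition (b) holds elsewhere. Apply Lemma 6 with $R=F(\sqrt d)$, and put $b=b(f,y)$. For $q\in\Sigma$ we have
$$(b,-D)_q=(b,d)_q=1,$$
because $b$ is a norm from $F(\sqrt d)$. In Case P we also have $(b,-D)_\infty=1$, because $b$ is a norm from the totally imaginary field $k$.

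On the other hand, $(b,-D)_v=-1$. By Hilbert reciprocity, there is a finite place $q\notin\Sigma\cup\{v\}$ with $(b,-D)_q=-1$. Lemma 3 gives a place $w\mid q$ of odd residue degree at which $x$ is supersingular. ∎

For CM points, Theorems A, B and C follow from (S2) and the Chebotarev density theorem. (In Theorem A(2), a CM curve must have $k_1=\mathbb Q$.) From now on we assume there is no CM.

### Proof of Theorem B

The hypothesis says that the field $k$ of Case R has a real place. Take $v$ to be its restriction to $F$, and apply Theorem 1. Changing the level to $U$ affects supersingularity at only finitely many primes. ∎

### Proof of Theorem A

Work in Case P, with $\tilde x$ above $j(E)$. Then $k\subset\mathbb Q(j(E))\subset k_1$.

Since $a_{\mathfrak p}=0$, the Frobenius of the reduction has square $-p$. So the formal group of $E$ satisfies
$$[-p](t)\equiv t^{p^2}\pmod p.$$
It is thus a Lubin–Tate group for $\mathbb Q_{p^2}$ and the uniformizer $-p$, and its endomorphism ring is $\mathbb Z_{p^2}$. Hence the place of $k$ below $\mathfrak p$ is a seed.

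If $k$ has no real place, apply Theorem 1. If it has one, then so does the subfield defined by the full Hecke orbit, and we apply Theorem 1 in Case R. This proves (1).

Under the hypothesis of (2), we have $k=\mathbb Q(j(E))=k_1$ in both cases. We obtain infinitely many supersingular places $w$ of $k_1$ of odd degree. A supersingular invariant has degree at most two over the prime field, so $j(E)\bmod w$ lies in the prime field.

For almost all $w$, this element generates the residue field, $E$ has good reduction, and the characteristic is at least $5$. For these $w$ the degree is one and $a_w(E)=0$. ∎

### Proof of Theorem C

Work in Case R. At a real place of its field of definition, complex conjugation acts on $H_1(E(\mathbb C),\mathbb Q)$ with eigenvalues $\pm1$. So there is a seed with split algebra, and $M$ is split. Every positive $e\in\mathbb Q$ then satisfies the hypotheses of Lemma 5.

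Scale $D$ by a square so that it is an integer. Repeat the proof of Theorem 1, with $\Sigma$ containing the primes dividing $2mD$ and with
$$R=\mathbb Q\big(\sqrt d,\ \sqrt e:\ e\text{ a prime dividing }2mD\big).$$
We obtain a prime $q\notin\Sigma$ that lies below a supersingular prime of $E$ and satisfies $(b,-D)_q=-1$. In particular, $-D$ is a non-residue modulo $q$.

If a prime $e\mid2mD$ were a non-residue modulo $q$, we would have $(b,-D)_q=(b,e)_q=1$, since $b$ is a norm from $R$. So all these primes are residues, and $-1$ is a non-residue.

It follows that $q\equiv7\pmod8$, and that $\left(\frac{-q}{e}\right)=\left(\frac eq\right)=1$ for every odd prime $e\mid m$. Thus $-q$ is a square modulo $m$. ∎

### Proof of Corollary D

We use one more standard fact. The square of Frobenius fixes the supersingular points of the adjoint tower away from the residue place [Ca, §11]. Stabilizers of points of that tower in a compact open subgroup are finite. Hence, at almost every supersingular place $w$, the element $\rho(\mathrm{Frob}_w)$ has finite order away from the residue characteristic.

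(1) Let $\mathbf G$ be the Mumford–Tate group of $A$, and let $h$ be its Hodge structure. The homomorphism $h$ projects nontrivially to each $\mathbb Q$-simple factor of $\mathbf G^{\rm ad}$, and the domain has dimension one. So $\mathbf G^{\rm ad}=\operatorname{Res}_{F/\mathbb Q}G$ for some $F$ and $B$ as in §2.

The point $\tilde x=[h,1]$ is algebraic, because $A$ is defined over $\overline{\mathbb Q}$ and the Shimura variety of $\mathbf G$ maps finitely to a Siegel variety. By functoriality of canonical models, $\rho$ agrees on an open subgroup with the adjoint image of the Galois representation of $A$.

An isogeny $A\to\overline A$ gives an automorphism of $H_1(A,\mathbb Q)$ that normalizes $\mathbf G$ and carries $h$ to its conjugate. The induced automorphism of $\mathbf G^{\rm ad}$ preserves the unique noncompact real factor. It is therefore $F$-linear, hence given by an element of $G(F)$. So the complex conjugate of $\tilde x$ lies in its Hecke orbit, and Theorem B applies.

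At almost all of the resulting primes, a power of Frobenius is central in $\mathbf G$. If $A$ has no factor of type IV, the connected centre of $\mathbf G$ consists of scalars, so the reduction is supersingular.

(2) The non-CM cases are instances of (1). The CM cases follow from the Shimura–Taniyama formula, applied at primes whose Frobenius is complex conjugation.

(3) The transcendental part $\mathcal T$ of $H^2$ has signature $(2,1)$, so $\mathrm{SO}(\mathcal T)=G$ for an indefinite quaternion algebra over $\mathbb Q$. By the Kuga–Satake construction [D], the period point is algebraic, and an open subgroup of the Galois group acts on $\mathcal T_\ell(1)$ through $\rho$.

Complex conjugation is an isometry of $\mathcal T$ exchanging $H^{2,0}$ and $H^{0,2}$. Either it or its negative lies in $G(\mathbb Q)$, so Theorem B applies. At almost all of the resulting primes, every Frobenius eigenvalue on $H^2(1)$ is a root of unity.

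(4) The CM case is classical. Otherwise, by [R], the centre of the geometric endomorphism algebra of the associated abelian variety is $\mathbb Q$. That variety is then geometrically isogenous to a power of an elliptic curve or of a surface with quaternionic multiplication. It is defined over $\mathbb Q$, so (1) applies.

At a supersingular prime $p$, the rational number $a_p^2/(\epsilon(p)p)$ is an integer of absolute value at most $4$. If it is nonzero and $p>3$, then $p$ ramifies in the coefficient field. So $a_p=0$ for almost all these primes. ∎
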